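# On the Passage from Root-$n$ Consistency to Efficiency for Smooth Functionals

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article asks whether a functional that can be estimated at the rate $\sqrt n$ can also be estimated efficiently. Le Cam's one-step theorem gives a positive answer in regular parametric models. In infinite-dimensional models, the answer has been found one functional at a time. We prove that if a smooth functional of a density has minimax mean squared error $O(1/n)$ on Hölder balls of order $s$, then its information bound is finite and is attained on Hölder balls of every order $s'>s$. The thresholds for root-$n$ estimation and for efficient estimation therefore always coincide. The root-$n$ estimator is arbitrary and is used as a black box. We apply it to signed subsamples that magnify the error of a pilot estimate, average over the subsamples, and extrapolate. The result allows linear constraints on the density, and extends to regression functionals under any class of design densities bounded above and below. Counterexamples show that the gain in smoothness, the required order of differentiability and the linear structure of the model cannot be dropped.

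## 1 Introduction

Two questions arise in the estimation of a functional $\psi(p)$ of an unknown distribution. One is whether the rate $\sqrt n$ is achievable. The other is whether the smallest asymptotic variance allowed by the information bound is achievable, which is what yields normal confidence intervals of optimal length. In a regular parametric model, the first answer settles the second, because one Newton step turns any $\sqrt n$-consistent estimator into an efficient one (Le Cam, 1956). In infinite-dimensional models the bound can still be computed, but Ritov and Bickel (1990) showed that it need not be attainable. When it can be attained has remained a basic question of semiparametric theory.

The classical examples share a pattern. For a density of Hölder order $s$ on $[0,1]^d$, the functional $\int p^2$ is root-$n$ estimable exactly when $s\ge d/4$, and efficiently estimable when $s>d/4$ (Bickel and Ritov, 1988; Laurent, 1996). Other integral functionals behave similarly (Birgé and Massart, 1995), as does the mean of a response that is missing at random (Robins et al., 2008; Liu et al., 2017). In each case the two thresholds agree, but the proof builds an estimator tailored to the functional and compares it with a separate lower bound.

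The general theories do not explain this agreement. Schick (1986) and Klaassen (1987) require an estimator of the efficient influence function with bias $o(n^{-1/2})$, which is the main difficulty. Ibragimov et al. (1986), Nemirovski (2000), Koltchinskii and Zhilova (2021), Koltchinskii and Li (2023) and Chang and Kuchibhotla (2026) give conditions under which all functionals of a given smoothness are efficiently estimable. These conditions are silent about an individual functional that remains root-$n$ estimable when they fail. Higher-order influence functions go further in structured models, but van der Vaart (2014) points out that no general method is available for balancing their bias and variance. To our knowledge, no earlier result deduces efficiency from a rate of convergence for general functionals in such models.

The obstacle is that a root-$n$ estimator may have both bias and non-linear noise of exact order $n^{-1/2}$. Averaging it over subsamples damps the noise but enlarges the bias. We instead use it to estimate only the remainder of a one-step expansion around a pilot $q$. If $p$ is slightly smoother than the estimator requires, the magnified density $q+a(p-q)$ stays in the model for some $a\to\infty$. We show that $n$ observations from $p$ can replace about $n/a^2$ observations from this density. Magnification thus multiplies the estimation error by $a$, while it multiplies the remainder by $a^2$.

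This argument leads to three findings. The first is an infinite-dimensional version of Le Cam's theorem: for every smooth functional, root-$n$ estimability at smoothness $s$ implies efficient estimability at every $s'>s$. The second is that the principle extends to slower initial rates and to models with covariates, with no smoothness of the design. The third is that its conditions are sharp. In particular, we find the exact number of derivatives, in the supremum norm, that the functional must have.

Several ingredients are borrowed. Averaging a bias-corrected statistic over overlapping subsamples of growing size, with a variance bound from Hoeffding's (1948) decomposition, is used by Zou et al. (2021); see also Mentch and Hooker (2016). We need a version of that bound for signed kernels. Undoing a known mixture by signed weights goes back to Warner (1965), and our extrapolation is of Richardson type (see Jiao and Han, 2020). The minimum-norm step in Algorithm 1 is a form of minimax linear estimation (Donoho, 1994; Hirshberg and Wager, 2021).

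Section 2 constructs the estimator and states the main theorem. Section 3 treats slower rates and covariates, and Section 4 treats variance estimation. Section 5 gives the counterexamples, and Section 6 concludes. The conditions and all proofs are in the Appendix.

## 2 Amplified Subsample Estimation

### 2.1 Models, functionals and efficiency

Let $Z_1,\dots,Z_n$ be i.i.d. with density $p$ on $\Omega=[0,1]^d$, and let $\mathbb P_n$ be their empirical measure. For $s=m+\beta$ with integer $m\ge0$ and $0<\beta\le1$, let $\|u\|_{C^s}$ be the maximum of the supremum norms of the derivatives of order at most $m$ and the $\beta$-Hölder seminorms of those of order $m$. The space $C^0$ consists of the continuous functions with the supremum norm.

Fix a density $p_*\in L^2$ and a closed subspace $\mathcal H$ of $\{u\in L^2:\int u=0\}$. We assume that the $C^\infty$ elements of $\mathcal H$ are dense in it. The models are
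$$
\mathcal P^s(R)=\{p\in p_*+\mathcal H:\ \|p\|_{C^s}\le R,\ p\ge 1/R\},\qquad \mathcal P^s=\bigcup_R\mathcal P^s(R).
$$
The largest $\mathcal H$ gives the nonparametric model. Smaller choices impose symmetry, known marginals or known moments.

The functional $\psi$ is defined on $\mathcal P^r$ for some $r\le s$, and has $M$ derivatives in the sense of Condition (C1). We call it *smooth* if this holds for every $M$. Examples include $\int\Phi(x,p,\nabla p,\dots)\,dx$ with smooth $\Phi$, multilinear functionals such as $\iiint p(x,y)p(y,z)p(z,x)$, and smooth functions of these.

The *efficient influence function* at $p\in\mathcal P^s$, if it exists, is the unique $\varphi_p$ such that
$$
p\varphi_p\in\mathcal H,\qquad D\psi(p)[w]=\int\varphi_p\,w\quad\text{for all }w\in\mathcal H\cap C^s. \tag{2.1}
$$
The information bound is $\sigma^2(p)=\int\varphi_p^2\,p$. We say that $\hat\psi$ is *efficient on a set $S$* if
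$$
\sup_{p\in S}\ n\,\mathrm E_p\{\hat\psi-\psi(p)-\mathbb P_n\varphi_p\}^2\to0. \tag{2.2}
$$
At each $p\in S$, such an estimator is regular and attains the bound of the convolution theorem (van der Vaart, 1998, Lemma 25.23). Its mean squared error is $\{\sigma^2(p)+o(1)\}/n$.

### 2.2 Estimating the remainder by amplification

We illustrate the idea before giving the general construction.

**Example 1.** Let $\psi(p)=\int p^2$, let $q$ be a pilot, and put $v=p-q$. The one-step estimator misses the remainder $\int v^2$, and
$$
\psi(q+av)-\psi(q)-aD\psi(q)[v]=a^2\int v^2 .
$$
Suppose that we could estimate the left side from $n/a^2$ draws from $q+av$, with error of order $a/\sqrt n$. Dividing by $a^2$ would estimate the remainder with error of order $1/(a\sqrt n)$, which is negligible as $a\to\infty$.

Such draws are not available, since $q+av=ap+(1-a)q$ has a negative weight. We can nevertheless reproduce the expectation of any statistic computed from them, without increasing its variance.

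Let $\mathcal P$ be any class of laws on a space $\mathcal Z$, and let $T_k$ estimate $\psi$ from $k$ observations. Let $\Lambda$ be a known nonnegative kernel on $\mathcal Z$ with mass at most $B$. For densities, $\Lambda(z,\cdot)$ will be the law with density $q$. Writing $|\cdot|$ for total mass, define
$$
P_t=tP+(1-t)P\Lambda,\qquad F(t)=|P_t|\,\psi\big(P_t/|P_t|\big),\qquad \Delta=F(1)-F(0)-F'(0).
$$
Our target is $\Delta$.

To allow for $|P_t|\ne1$, add a dummy point $\dagger$ to $\mathcal Z$. For a bounded function $f$ on $\mathcal Z\cup\{\dagger\}$, put $\bar f=f-f(\dagger)$ and define the signed kernel
$$
K_tf(z)=f(\dagger)+\tfrac12\{t\bar f(z)+(1-t)\Lambda\bar f(z)\},\qquad z\in\mathcal Z.
$$
Let $k=\lfloor n/(50Ba^2)\rfloor$. Let $h(z_1,\dots,z_k)=2NT_N/k$, where $T_N$ is evaluated at the $N$ arguments different from $\dagger$, and $T_0=0$. We average over all subsamples of size $k$ and then extrapolate:
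$$
U_t=\binom nk^{-1}\sum_{|I|=k}(K_t^{\otimes k}h)(Z_I),\qquad
\hat\Delta=\sum_{i=1}^M w_i\,U_{ai/M}. \tag{2.3}
$$
Here $w_i=\ell_i(1/a)-\ell_i(0)-\ell_i'(0)/a$, and $\ell_1,\dots,\ell_M$ are the Lagrange polynomials for the nodes $1/M,2/M,\dots,1$.

Conditions (C4)–(C5) say that $T_k$ has root mean squared error $O(k^{-\alpha})$ on $\mathcal P$, that the path $P_t$ stays in the model for $0\le t\le a$, and that $F^{(M-1)}$ is $L$-Lipschitz.

**Theorem 1.** *Under Conditions (C4)–(C5), if $a\ge1$ and $n\ge50Ba^2$, then*
$$
\{\mathrm E_P(\hat\Delta-\Delta)^2\}^{1/2}\le C\Big\{a^{-2}\big(a^2/n\big)^{\alpha}+a^{M-2}L\Big\},
$$
*where $C$ depends only on $B$ and $M$.*

For $\alpha=1/2$, the first term is $1/(a\sqrt n)$, as anticipated in Example 1. The theorem uses nothing about $T_k$ except its risk.

### 2.3 Asymptotic theory for the efficient estimator

Fix $s'>s$ and $R$, and put $\mathcal K=\mathcal P^{s'}(R)$. Choose $R_1$ with $\mathcal K\subset\mathcal P^s(R_1/2)$, and let $T_k$ be root-$n$ estimators on $\mathcal P^s(R_1)$.

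> **Algorithm 1.** Obtaining an efficient estimator from a root-$n$ estimator.
>
> 1. Set $a=\log n$. Choose $\gamma$ with $1/(2M)<\gamma<(s'-r)/(2s'+d)$, and set $\tau=(an^{-\gamma})^{M-1}$.
> 2. Split the sample in halves. From the first half, compute the pilot $q\in\mathcal K$ of Lemma 3.
> 3. Let $g_q$ minimize $\int g^2q$ over $g\in L^2$, subject to $|\int(g-\varphi_q)w|\le\tau\|w\|_{C^r}$ for all $w\in\mathcal H\cap C^s$.
> 4. From the second half, compute the sample mean $\bar g_q$ of $g_q$. Also compute $\hat\Delta$ in (2.3), with $\Lambda(z,\cdot)$ having density $q$, and truncate it to $[-1,1]$. Form $\psi(q)+\bar g_q+\hat\Delta$.
> 5. Repeat with the halves exchanged.
>
> **Result:** the average $\hat\psi$ of the two estimates, weighted by the sizes of the halves used in Step 4.

**Theorem 2.** *Assume Conditions (C1)–(C3) with $\alpha=1/2$. Then $\varphi_p$ exists at every $p\in\mathcal P^s$. The estimator of Algorithm 1 has mean squared error $O(1/n)$ uniformly on $\mathcal K$. It is efficient on every $S\subset\mathcal K$ for which $\{\varphi_p:p\in S\}$ is relatively compact in $L^2$.*

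*In particular, it is efficient at every point of $\mathcal K$. It is efficient on all of $\mathcal K$ if $p\mapsto\varphi_p$ is continuous from $(\mathcal K,\|\cdot\|_\infty)$ to $L^2$.*

The existence of the influence function is a conclusion of the theorem, and its continuity is not assumed. Step 3 removes the oscillating part of $\varphi_q$ when continuity fails. Condition (C3) requires $M(s'-r)/(2s'+d)>1/2$, which a smooth functional satisfies for every $s'>s$. This gives the following corollary.

**Corollary 1.** *For a smooth functional, the following two numbers are equal.*

*(i) The infimum of all $s\ge r$ such that every $\mathcal P^s(R)$ admits an estimator with maximal mean squared error $O(1/n)$.*

*(ii) The infimum of all $s\ge r$ such that every $\mathcal P^s(R)$ admits such an estimator that is also efficient at each of its points.*

Thus the two properties can differ at no more than one value of $s$. An upper bound on the rate, proved by any method, settles efficiency at all larger values.

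## 3 Slower Rates and Models with Covariates

### 3.1 Starting from a slower rate

Algorithm 1 lets $a$ grow slowly. If $a$ is a power of $n$, the first term in Theorem 1 can be negligible even when $\alpha<1/2$.

**Theorem 3.** *Let $\psi$ be smooth, and assume Condition (C2) for some $\alpha\in[0,1/2]$. Suppose that*
$$
s'>s+(1-2\alpha)(s+d/2).
$$
*Suppose also that $\varphi_p$ exists for the model $\mathcal P^{s'}$ and is continuous from $(\mathcal K,\|\cdot\|_\infty)$ to $L^2$. Then some estimator is efficient on $\mathcal K=\mathcal P^{s'}(R)$.*

The case $s=r=\alpha=0$ needs no initial estimator and gives the classical one-step condition $s'>d/2$. The case $\alpha=1/2$ gives $s'>s$. When the influence function is continuous, a rate $n^{-1/2+o(1)}$ at smoothness $s$ is also enough for every $s'>s$.

### 3.2 Regression functionals with an arbitrary design class

Let $Z=(X,Y)$, where $X\in\Omega$ and $Y$ lies in a finite set $\mathcal Y$. Fix a nonzero vector $c\in[0,\infty)^{\mathcal Y}$, and vectors $e_1,\dots,e_J$ that together with $c$ span $\mathbb R^{\mathcal Y}$. Let $\mathcal G$ be any set of densities on $\Omega$ lying between two fixed positive constants.

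For $\mathbf s=(s_1,\dots,s_J)$, let $\mathcal Q^{\mathbf s}(R)$ consist of the laws $P(dx,y)=\eta_y(x)G(dx)$ such that the density of $G$ is proportional to an element of $\mathcal G$, and
$$
c^\top\eta\equiv1,\qquad 1/R\le\eta_y\le R,\qquad \|e_j^\top\eta\|_{C^{s_j}}\le R\quad(j\le J). \tag{3.1}
$$
Let $\Phi$ be $C^\infty$ and positively homogeneous of degree one on $(0,\infty)^{\mathcal Y}$. The functional and its nonparametric influence function are
$$
\psi(P)=\int\Phi(\eta)\,dG,\qquad \varphi_P(x,y)=\partial_y\Phi(\eta(x))-\psi(P).
$$

**Example 2.** If $c=(1,\dots,1)$, then $\eta$ is the conditional law of $Y$ given $X$. Expected conditional covariances, conditional entropies and conditional mutual informations all have the form above.

**Example 3.** For a binary response missing at random, take $\mathcal Y=\{*,0,1\}$ and $c=(0,1,1)$. Then $\eta_*$ is the odds of missingness and $\eta_1$ is the regression function. The mean response corresponds to $\Phi(\eta)=(\eta_*+\eta_0+\eta_1)\eta_1/(\eta_0+\eta_1)$.

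**Theorem 4.** *Suppose that the minimax mean squared error over $\mathcal Q^{\mathbf s}(R)$ is $O(1/n)$ for every $R$. If $s_j'>s_j$ for all $j$, then for every $R$ some estimator satisfies (2.2) on $\mathcal Q^{\mathbf s'}(R)$ with influence function $\varphi_P$.*

This estimator is efficient wherever the tangent space is full. The class $\mathcal G$ is the same in the hypothesis and the conclusion, and may be arbitrarily rough. For Example 3, efficiency above the root-$n$ threshold is known (Liu et al., 2017). Theorem 4 gives it for every $\Phi$ and every $\mathcal G$, without locating the threshold.

## 4 Variance Estimation

Inference requires an estimator of $\sigma^2(p)$, and Algorithm 1 already contains one. Let $\hat\sigma^2$ be the average of the two minimum values $\int g_q^2q$ found in Step 3.

**Theorem 5.** *For $S$ as in Theorem 2, $\hat\sigma^2-\sigma^2(p)\to0$ in probability, uniformly on $S$. If $\inf_S\sigma(p)>0$, then $\sqrt n\{\hat\psi-\psi(p)\}/\hat\sigma$ converges to $N(0,1)$ uniformly on $S$.*

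Hence a bound on the risk of one estimator yields confidence intervals of asymptotically exact level, even if that estimator has no limiting distribution.

## 5 Sharpness of the Conditions

In this section, $\mathcal H$ is the space of all functions in $L^2$ with integral zero, and $r=0$. Condition (C3) then reads $s'>s$ and $M>1+d/(2s')$.

**Theorem 6.**

*(i) The smooth functional $\int p^2$ is root-$n$ estimable on every $\mathcal P^{d/4}(R)$, and its influence function is continuous. No estimator is efficient on $\mathcal P^{d/4}(2)$.*

*(ii) Let $s'>0$ and $2\le M\le1+d/(2s')$. There is a functional that satisfies (C1), has a continuous influence function and is root-$n$ estimable on every $\mathcal P^0(R)$, but for which no estimator is efficient on $\mathcal P^{s'}(2)$.*

*(iii) Let $\psi(p)=\int p^2$. Suppose that each $X\sim p$ is observed together with an independent Bernoulli variable of mean $\psi(p)/\{1+\psi(p)\}$. Then $\psi$ is root-$n$ estimable on every $\mathcal P^0(R)$. For $0<s'\le d/4$, no estimator is efficient on $\mathcal P^{s'}(2)$.*

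All three parts concern the uniform conclusion of Theorem 2. Part (i) follows from the classical construction for quadratic functionals (Bickel and Ritov, 1988; Birgé and Massart, 1995), and shows that $s'=s$ is not allowed. Part (ii) shows that the condition on $M$ is exact. It adapts the packing argument of Nemirovski (2000) and Koltchinskii and Zhilova (2021) so that the functional stays root-$n$ estimable. Part (iii) shows that the theorem fails for general smooth nonlinear parametrizations.

## 6 Conclusion

We have shown that, for smooth functionals in linear density models, the information bound is attainable as soon as the rate $\sqrt n$ is attainable on a slightly larger Hölder class. The same principle holds for regression functionals under rough designs. The proof needs only a risk bound for the initial estimator.

Two questions remain. First, our result is one of existence: the statistic (2.3) involves all subsamples and signed integrals, and we do not know when it can be computed in polynomial time. Second, Theorem 4 covers some models that are not convex, while Theorem 6(iii) excludes others. It would be useful to characterize the nonlinear models in which the principle holds.

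## Appendix

Appendix A.1 lists the conditions, Appendix A.2 proves five lemmas, and Appendix A.3 proves the theorems. Constants $C$ do not depend on $n$ or on the unknown distribution, and $n$ is taken sufficiently large. We write $\|\cdot\|_2$ for the Lebesgue $L^2$ norm and $\mathcal W=\mathcal H\cap C^s$.

### A.1 Technical Conditions

**(C1)** For some $r\ge0$ and integer $M\ge2$, the map $\psi:\mathcal P^r\to\mathbb R$ is $M-1$ times Fréchet differentiable in the $C^r$ norm. Its derivative $D^{M-1}\psi$ is Lipschitz on each $\mathcal P^r(R)$.

**(C2)** We have $s\ge r$, and $\inf_T\sup_{p\in\mathcal P^s(R)}\mathrm E_p\{T-\psi(p)\}^2=O(n^{-2\alpha})$ for every $R$.

**(C3)** We have $s'>s$ and $M(s'-r)/(2s'+d)>1/2$.

**(C4)** For some $B\ge1$ and $\alpha\in[0,1/2]$, the quantities $|\psi|$, $|T_k|$ and $\Lambda(z,\mathcal Z)$ are at most $B$. For all $k\ge1$, $T_k$ is symmetric and $\sup_{P\in\mathcal P}\mathrm E_P\{T_k-\psi(P)\}^2\le Bk^{-2\alpha}$.

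**(C5)** For $0\le t\le a$, we have $P/2\le P_t\le3P/2$ and $P_t/|P_t|\in\mathcal P$. The function $F$ has $M-1\ge1$ derivatives on $[0,a]$, and $F^{(M-1)}$ is $L$-Lipschitz.

Under (C1), $\psi$ and $D\psi$ are bounded on the bounded convex sets $\mathcal P^r(R)$. Truncating and symmetrizing an estimator do not increase its risk. Hence (C2) supplies estimators as in (C4).

### A.2 Technical Lemmas

**Lemma 1.** *Let $P$ and $Q$ be probability measures. Let $K$ be a bounded signed kernel with $K1=1$, $PK=Q$ and $P(Kf)^2\le\kappa Qf^2$ for all bounded $f$, where $\kappa\ge1$. Let $h$ be bounded and symmetric in $k\le n/\kappa$ arguments. Then the $U$-statistic $U$ with kernel $K^{\otimes k}h$, based on $n$ draws from $P$, satisfies*
$$
\mathrm EU=Q^kh,\qquad \operatorname{Var}U\le(\kappa k/n)\operatorname{Var}_{Q^k}h .
$$

*Proof.* The first claim follows from $PK=Q$. For the second, write the Hoeffding decomposition under $Q$ as $h=\sum_{A\subset\{1,\dots,k\}}h_{|A|}(z_A)$. For $j\ge1$, $h_j$ is bounded and symmetric, and has $Q$-integral zero in each argument. Moreover $\operatorname{Var}h=\sum_{j\ge1}\binom kjQ^jh_j^2$.

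Put $\tilde h_j=K^{\otimes j}h_j$. Since $K1=1$, we have $K^{\otimes k}h=\sum_A\tilde h_{|A|}(z_A)$. Since $PK=Q$, each $\tilde h_j$ with $j\ge1$ has $P$-integral zero in each argument. This is therefore the Hoeffding decomposition under $P$.

Applying the $L^2$ bound one coordinate at a time gives $P^j\tilde h_j^2\le\kappa^jQ^jh_j^2$. By orthogonality and $\binom kj/\binom nj\le(k/n)^j$,
$$
\operatorname{Var}U=\sum_{j=1}^k\binom kj^2\binom nj^{-1}P^j\tilde h_j^2\le\sum_{j=1}^k\Big(\frac{\kappa k}n\Big)^j\binom kjQ^jh_j^2\le\frac{\kappa k}n\operatorname{Var}h.\qquad\square
$$

**Lemma 2.** *Let $a\ge1$, $\nu\in\{1,2\}$ and $m\ge\nu$. Let $\ell_i$ be the Lagrange polynomials for the nodes $i/m$, $1\le i\le m$, and put $w_i=\ell_i(1/a)-\sum_{j<\nu}\ell_i^{(j)}(0)a^{-j}$. Then $\sum_i|w_i|\le C_ma^{-\nu}$. If $f^{(m-1)}$ is $L$-Lipschitz on $[0,a]$, then*
$$
\Big|f(1)-\sum_{j<\nu}f^{(j)}(0)-\sum_iw_if(ai/m)\Big|\le C_ma^{m-\nu}L.
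$$

*Proof.* The bound on the weights is Taylor's theorem for $\ell_i$ on $[0,1]$. If $f$ is a polynomial of degree less than $m$, then $f(t)=\sum_if(ai/m)\ell_i(t/a)$, so the left side vanishes. We may therefore subtract from $f$ its Taylor polynomial of degree $m-1$ at zero. Then $f^{(j)}(0)=0$ for $j<\nu$ and $|f(t)|\le Lt^m$. The left side is at most $L(1+a^m\sum_i|w_i|)$. $\square$

**Lemma 3.** *There is an estimator $q$ with finitely many values, all in $\mathcal K$, such that for each $p\in\mathcal K$, with probability at least $1-n^{-2}$,*
$$
\|q-p\|_{C^\nu}\le C_\nu(\log n/n)^{(s'-\nu)/(2s'+d)}\qquad(0\le\nu<s').
$$

*Proof.* Partition $\Omega$ into cubes of side $b\asymp(\log n/n)^{1/(2s'+d)}$. On each cube, project the empirical measure onto the polynomials of degree less than $s'$, and call the result $\tilde p$. Its bias is $O(b^{s'})$ by Taylor's theorem. By Bernstein's inequality and a union bound over the coefficients, its random error is at most $C\{\log n/(nb^d)\}^{1/2}\asymp b^{s'}$ in the supremum norm, with the stated probability.

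The set $\mathcal K$ is compact in the supremum norm. Let $q$ be the point nearest to $\tilde p$ in a finite $b^{s'}$-net of $\mathcal K$. Then $\|q-p\|_\infty\le Cb^{s'}$ and $\|q-p\|_{C^{s'}}\le2R$. The claim follows from the interpolation inequality
$$
\|u\|_{C^\nu}\le C\|u\|_\infty^{1-\nu/s'}\|u\|_{C^{s'}}^{\nu/s'} \tag{A.1}
$$
(Hörmander, 1976, Appendix A). $\square$

Because $q$ has finitely many values, Algorithm 1 raises no measurability issues.

**Lemma 4.** *Assume (C1) and (C2) with $\alpha=1/2$. For each $R$, we have $|D\psi(p)[w]|\le C\|w\|_2$ for all $p\in\mathcal P^s(R)$ and $w\in\mathcal W$. Consequently $\varphi_p$ exists and $\|\varphi_p\|_2\le C$ on $\mathcal P^s(R)$.*

*Proof.* Let $\|w\|_2=1$ and $p'=p+k^{-1/2}w$. For large $k$, $p'\in\mathcal P^s(2R)$. Let $T_k$ have mean squared error at most $C/k$ on this set.

The $\chi^2$ divergence between the $k$-fold products is at most $(1+R/k)^k-1\le e^R$. By the Cauchy–Schwarz inequality, $|\mathrm E_{p'}T_k-\mathrm E_pT_k|\le Ck^{-1/2}$. Both biases are also at most $Ck^{-1/2}$. Hence $|\psi(p')-\psi(p)|\le Ck^{-1/2}$, and letting $k\to\infty$ proves the bound.

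Since $\mathcal W$ is dense in $\mathcal H$, the derivative has a Riesz representer $u_p\in\mathcal H$ for the inner product $\int uw/p$. Take $\varphi_p=u_p/p$. $\square$

Call $(p,q)\in\mathcal K^2$ *good* if it satisfies the bounds of Lemma 3 for a half sample. Put $v=p-q$ and $\rho=n^{-\gamma}$. For good pairs, $\|v\|_{C^r}\le\rho$ and $a\|v\|_{C^s}\to0$ uniformly. Hence $p_t=q+tv$ satisfies
$$
p_t\in\mathcal P^s(R_1),\qquad p/2\le p_t\le3p/2\qquad(0\le t\le a). \tag{A.2}
$$

**Lemma 5.** *Under the conditions of Theorem 2, $g_q$ is well defined, $\int g_qq=0$ and $\|g_q\|_2\le C$. For $S$ as in that theorem, $\|g_q-\varphi_p\|_2\to0$ uniformly over good pairs with $p\in S$.*

*Proof.* The constraint set in Step 3 is closed and convex, contains $\varphi_q$, and is invariant under adding constants. This proves the first three claims.

For $w\in\mathcal W$, let $f(t)=D\psi(p_t)[w]$. By (A.2) and Lemma 4, $|f|\le C\|w\|_2$ on $[0,a]$. By (C1), $f^{(M-2)}$ is Lipschitz with constant $C\rho^{M-1}\|w\|_{C^r}$. Apply Lemma 2 with $\nu=1$ and $m=M-1$. Since $Ca^{M-2}\rho^{M-1}\le\tau$ for large $n$,
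$$
\Big|\int(\varphi_q-\varphi_p)w\Big|\le\frac Ca\|w\|_2+\tau\|w\|_{C^r}. \tag{A.3}
$$

Regard the left integral as a linear functional on the diagonal $\{(w,w):w\in\mathcal W\}$ of $L^2\times C^r$, normed by the right side. Extend it by the Hahn–Banach theorem. The first component of the extension is a function $A$ with $\|A\|_2\le C/a$ and
$$
\Big|\int(\varphi_q-\varphi_p-A)w\Big|\le\tau\|w\|_{C^r}\qquad(w\in\mathcal W).
$$
Thus $\varphi_p+A$ is feasible in Step 3. Since $q/p\to1$ uniformly, minimality gives $\int g_q^2p\le\int\varphi_p^2p+o(1)$. Expanding the square,
$$
\int(g_q-\varphi_p)^2p\le o(1)-2\int(g_q-\varphi_p)\,p\varphi_p .
$$
By feasibility of $g_q$ and (A.3), for every $w\in\mathcal W$ the last integral is bounded in absolute value by
$$
C\|p\varphi_p-w\|_2+Ca^{-1}\|w\|_2+2\tau\|w\|_{C^r}.
$$
The set $\{p\varphi_p:p\in S\}$ is relatively compact in $\mathcal H$, so it has a finite $\varepsilon$-net in $\mathcal W$. Choose $w$ from this net. Let $n\to\infty$, so that $a\to\infty$ and $\tau\to0$, and then let $\varepsilon\to0$. $\square$

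### A.3 Proofs of Theorems

**Proof of Theorem 1.** Fix $t\in[0,a]$ and put $\mu=|P_t|\in[1/2,3/2]$. By definition, $K_t1=1$ and
$$
PK_t=Q_t:=\tfrac12P_t+(1-\mu/2)\delta_\dagger .
$$
This is a probability measure with $Q_t\{\dagger\}\ge1/4$ and $Q_t\ge P/4$ on $\mathcal Z$. Hence $|f(\dagger)|\le2\|f\|_{L^2(Q_t)}$ and $\|\bar f\|_{L^2(P)}\le4\|f\|_{L^2(Q_t)}$.

By the Cauchy–Schwarz inequality and $P\Lambda=P_0\le3P/2$, we have $P(\Lambda\bar f)^2\le(3B/2)P\bar f^2$. Therefore
$$
\|K_tf\|_{L^2(P)}\le\big\{2+2a\big(1+\sqrt{3B/2}\big)\big\}\|f\|_{L^2(Q_t)}\le7a\sqrt B\,\|f\|_{L^2(Q_t)}.
$$
Lemma 1 applies with $\kappa=50Ba^2$, and gives $\mathrm E_P\{U_t-F(t)\}^2\le Q_t^k\{h-F(t)\}^2$.

Under $Q_t^k$, the count $N$ is binomial with parameters $k$ and $\mu/2$. Given $N$, the retained points are i.i.d. from $\bar P=P_t/\mu\in\mathcal P$. Since
$$
h-F(t)=\frac{2N}k\{T_N-\psi(\bar P)\}+\Big(\frac{2N}k-\mu\Big)\psi(\bar P),
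$$
its second moment is at most $8B\,\mathrm E(N^{2-2\alpha})/k^2+2B^2/k\le Ck^{-2\alpha}$.

Thus each $U_t$ has root mean squared error at most $C(a^2/n)^\alpha$. Lemma 2 with $\nu=2$ and $m=M$, together with Minkowski's inequality, completes the proof. $\square$

**Proof of Theorem 2.** Lemma 4 gives the existence of $\varphi_p$. Consider one of the two estimates in Algorithm 1, and condition on its pilot $q$. Let $\mathbb P'$ be the empirical measure of the other half.

Here $F(t)=\psi(p_t)$, so $\psi(p)=\psi(q)+\int\varphi_qv+\Delta$. Using $\int g_qq=0$ and $P\varphi_p=0$, we obtain
$$
\psi(q)+\mathbb P'g_q+\hat\Delta-\psi(p)-\mathbb P'\varphi_p
=(\mathbb P'-P)(g_q-\varphi_p)+\int(g_q-\varphi_q)v+(\hat\Delta-\Delta). \tag{A.4}
$$
Suppose that $(p,q)$ is good. We bound the three terms on the right.

The first has second moment at most $C\|g_q-\varphi_p\|_2^2/n$. By Lemma 5, this is $O(1/n)$ uniformly on $\mathcal K$ and $o(1/n)$ uniformly on $S$.

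Since $v\in\mathcal W$, the second is at most $\tau\rho=a^{M-1}n^{-M\gamma}=o(n^{-1/2})$ in absolute value.

For the third, (A.2) and (C1) verify (C5) with $\mathcal P=\mathcal P^s(R_1)$ and $L=C\rho^M$. Also $|\Delta|\le C\rho\le1$, so truncation can only reduce the error. By Theorem 1, the root mean squared error is at most
$$
C\{(a\sqrt n)^{-1}+a^{M-2}n^{-M\gamma}\}=o(n^{-1/2}).
$$

The pair fails to be good with probability $O(n^{-2})$. In that case, the left side of (A.4) has bounded conditional second moment, because $\psi$, the truncated $\hat\Delta$, $\|g_q\|_2$ and $\|\varphi_p\|_2$ are all bounded.

The weighted average of the two terms $\mathbb P'\varphi_p$ is $\mathbb P_n\varphi_p$. This proves (2.2) on $S$ and the uniform risk bound on $\mathcal K$. Finally, a singleton is compact, and so is a continuous image of $\mathcal K$. $\square$

**Proof of Theorem 3.** The condition on $s'$ is equivalent to the existence of $b$ with
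$$
\frac{1-2\alpha}{4(1-\alpha)}<b<\frac{s'-s}{2s'+d}.
$$
Run Algorithm 1 with $a=n^b$, with $g_q=\varphi_q$, and with the estimators $T_k$ supplied by (C2). Since $b<1/2$, we have $n/a^2\to\infty$. For good pairs, $a\|v\|_{C^s}\le n^{-\varepsilon}$ for some $\varepsilon>0$, so (A.2) holds. Choose $M>1/(2\varepsilon)$.

Theorem 1 bounds the root mean squared error of $\hat\Delta$ by $C\{n^{-\alpha-2b(1-\alpha)}+n^{-M\varepsilon}\}=o(n^{-1/2})$. The second term of (A.4) vanishes. The first is negligible because $p\mapsto\varphi_p$ is uniformly continuous on the compact set $\mathcal K$. The rest of the preceding proof is unchanged. $\square$

**Proof of Theorem 4.** We first construct a pilot. Partition $\Omega$ into cubes $I$ of volume of order $n^{-1/2}$. On $I$, estimate $\eta_y$ by $\mathbb P_n(I\times\{y\})/\sum_{y'}c_{y'}\mathbb P_n(I\times\{y'\})$, or by zero if the denominator vanishes.

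The population version of this ratio is the $G$-average of $\eta_y$ over $I$. Each $\eta_y$ is Hölder continuous by the spanning assumption, and $G(I)\asymp n^{-1/2}$. Bernstein's inequality therefore gives a uniform error of at most a negative power of $n$, with probability at least $1-n^{-2}$.

As in Lemma 3, move to the nearest point $\hat\eta$ in a fine finite net of the set (3.1) with indices $\mathbf s'$, and apply (A.1). For some $\varepsilon>0$, with the same probability,
$$
\|\hat\eta-\eta\|_\infty+\max_j\|e_j^\top(\hat\eta-\eta)\|_{C^{s_j}}\le n^{-\varepsilon}.
$$

Compute $\hat\eta$ from one half of the sample, and let
$$
\Lambda((x,y),\cdot)=c_y\sum_{y'}\hat\eta_{y'}(x)\,\delta_{(x,y')} .
$$
Since $c^\top\eta=1$, we have $P\Lambda=\hat\eta G$. Hence $P_t=\eta_tG$ with $\eta_t=\hat\eta+t(\eta-\hat\eta)$, and $F(t)=\int\Phi(\eta_t)\,dG$.

Take $a=\log n$ and $M\ge2$ with $M\varepsilon>1/2$. On the event above, (C5) holds with $\mathcal P=\mathcal Q^{\mathbf s}(R_1)$ for a fixed $R_1$, and with $L=Cn^{-M\varepsilon}$. Indeed, normalizing $P_t$ only rescales $G$. Moreover $\Delta\to0$ uniformly on this event. By Theorem 1, the truncated $\hat\Delta$ has root mean squared error $o(n^{-1/2})$.

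Let $\hat g(x,y)=\partial_y\Phi(\hat\eta(x))$. Euler's identity gives $F(0)+F'(0)=P\hat g$. On the other half of the sample, use the estimator $\mathbb P'\hat g+\hat\Delta$. Then
$$
\mathbb P'\hat g+\hat\Delta-\psi(P)-\mathbb P'\varphi_P=(\mathbb P'-P)\{\hat g-\varphi_P-\psi(P)\}+(\hat\Delta-\Delta).
$$
The function in braces is uniformly $O(n^{-\varepsilon})$. On the exceptional event the left side is bounded. Exchanging the halves and averaging proves the theorem. $\square$

**Proof of Theorem 5.** For good pairs with $p\in S$, Lemma 5 and $\|q-p\|_\infty\to0$ give $\int g_q^2q-\sigma^2(p)\to0$ uniformly. Relative compactness in $L^2$ makes $\{\varphi_p^2:p\in S\}$ uniformly integrable, and the densities are bounded. Lindeberg's theorem therefore applies along every sequence in $S$. The result follows from (2.2) and Slutsky's theorem. $\square$

**Proof of Theorem 6.** Take compactly supported orthonormal wavelets of sufficient regularity (Daubechies, 1992). At each large level $\ell$, select $J=J_\ell\asymp2^{\ell d}$ wavelets $b_{\ell1},\dots,b_{\ell J}$ with disjoint supports in $\Omega$. They integrate to zero and are orthonormal across all levels, and $\sum_ib_{\ell i}^2\le CJ$. For $\xi\in\{-1,1\}^J$, put $p_\xi=1+\lambda\sum_i\xi_ib_{\ell i}$. For the fixed orders $\nu$ used below,
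$$
\|p_\xi-1\|_{C^\nu}\le C\lambda J^{1/2+\nu/d}. \tag{A.5}
$$

*Part (i).* Let $\Pi$ project onto piecewise polynomials of degree less than $d/4$ on a grid of order $n$ cubes. The second-order $U$-statistic with the kernel of $\Pi$ has bias of size $\|p-\Pi p\|_2^2=O(n^{-1/2})$ and variance $O(1/n)$. The influence function $2\{p-\psi(p)\}$ is continuous.

Now take $n=J$ and $\lambda=cn^{-3/4}$ with $c>0$ small. By (A.5), $p_\xi\in\mathcal P^{d/4}(2)$. Also $\psi(p_\xi)=1+c^2n^{-1/2}$ and $\|\varphi_{p_\xi}\|_2\to0$. The uniform mixture of the $n$-fold products has a likelihood ratio, relative to $p=1$, with second moment
$$
\mathrm E_{\xi,\xi'}(1+\lambda^2\xi^\top\xi')^n\le\{\cosh(n\lambda^2)\}^J\le e^{c^4/2}.
$$
The mixture is therefore contiguous to the $n$-fold product of the uniform density. An efficient estimator would have $\sqrt n(\hat\psi-1)\to0$ under the latter and $\sqrt n(\hat\psi-1)\to c^2$ under the former, in probability. This contradicts contiguity.

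*Part (ii).* At level $\ell$, let $n=n_\ell=\lceil J^{1+2s'/d}\rceil$ and $\lambda=cn^{-1/2}$. For small $c$, (A.5) gives $p_\xi\in\mathcal P^{s'}(2)$.

By the Varshamov–Gilbert bound (Tsybakov, 2009, Lemma 2.9), there is a set $\Xi\subset\{-1,1\}^J$ of size at least $2^{J/8}$ with pairwise Hamming distances at least $J/8$. The Kullback–Leibler divergence of $n$ draws from $p_\xi$, relative to $n$ uniform draws, is at most $n\lambda^2J=c^2J$. For small $c$ and large $\ell$, Fano's inequality shows that any estimator of a uniformly chosen $\xi\in\Xi$ errs with probability at least $1/2$.

It follows that some coordinate $i_\ell$ cannot be estimated with error probability below $1/64$. Otherwise the coordinate estimators would have expected Hamming error below $J/64$. By Markov's inequality, the nearest element of $\Xi$ would then be correct with probability at least $3/4$.

Put $\delta=\delta_\ell=\lambda\sqrt J/4\asymp n^{-s'/(2s'+d)}$. Let $\chi$ be smooth, equal to one on $(-\infty,1/4]$ and zero on $[1,\infty)$. With $\theta_\ell(p)=(\int pb_{\ell i})_{i\le J}$, define
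$$
f_\ell(\theta)=n_\ell^{-1/2}\sum_{\xi\in\Xi}\xi_{i_\ell}\,\chi\big(\|\theta-\lambda\xi\|^2/\delta^2\big),\qquad
\psi(p)=\sum_\ell f_\ell(\theta_\ell(p)).
$$
The bumps in $f_\ell$ have disjoint supports that avoid the origin. Hence $\|D^jf_\ell\|\le C_jn_\ell^{-1/2}\delta_\ell^{-j}$. By the assumption on $M$, this is $O(1)$ for $j=M$, and is summable in $\ell$ for $j<M$. Since $\sum_\ell\|\theta_\ell(u)\|^2\le\|u\|_2^2$, the Cauchy–Schwarz inequality shows that $D^{M-1}\psi$ is Lipschitz in $L^2$. Thus (C1) holds and the influence function is continuous.

Given $k$ observations from $p\le R$, use the estimator $\sum_{\ell:n_\ell\le k}f_\ell(\hat\theta_\ell)$, where $\hat\theta_\ell$ is the vector of empirical coefficients. Expand each term to first order around $\theta_\ell$. The error has three parts.

- The linear term at level $\ell$ has mean zero and standard deviation at most $C\|Df_\ell\|k^{-1/2}\le C(J_\ell k)^{-1/2}$.
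- Since $\mathrm E\|\hat\theta_\ell-\theta_\ell\|^4\le CJ_\ell^2/k^2$, the remainder at level $\ell$ has $L^2$ norm at most $C\|D^2f_\ell\|J_\ell/k\le Cn_\ell^{1/2}/k$.
- The omitted levels contribute at most $\sum_{\ell:n_\ell>k}n_\ell^{-1/2}$.

Both $J_\ell$ and $n_\ell$ grow geometrically, so each part sums to $O(k^{-1/2})$. Hence $\psi$ is root-$n$ estimable on $\mathcal P^0(R)$.

For $\xi\in\Xi$, we have $\psi(p_\xi)=\xi_{i_\ell}n_\ell^{-1/2}$ and $\varphi_{p_\xi}=0$. The sign of an efficient estimator would therefore recover $\xi_{i_\ell}$ from $n_\ell$ observations with error probability tending to zero. This contradicts the choice of $i_\ell$.

*Part (iii).* Since $1\le\psi\le R$, a truncated smooth transform of the Bernoulli sample mean has mean squared error $O(1/n)$.

The function $2\{p(X)-\psi(p)\}$ is a gradient in this model, so its norm bounds that of the efficient influence function. The latter therefore tends to zero along the alternatives of Part (i). These alternatives lie in $\mathcal P^{s'}(2)$ for small $c$.

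Under all of them, the Bernoulli mean takes a common value $1/2+O(n^{-1/2})$. This multiplies the second moment of the likelihood ratio by $\{1+O(1/n)\}^n=O(1)$. The contiguity argument of Part (i) applies again, which completes the proof. $\square$
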